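# THE RIEMANN SURFACES OF THE PAINLEVÉ VI TRANSCENDENTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the topology of the Riemann surface of an arbitrary solution, algebraic or not, of the sixth Painlevé equation. For all values of the parameters we show that this surface is of finite type, unless the solution is of Riccati type. The main result concerns the family PVI$_\mu$, with $\beta=\gamma=0$, $\delta=\frac12$, $2\alpha=(2\mu-1)^2$. The Riemann surfaces of its solutions have finitely many topological types if and only if $\mu$ is not a half-integer, that is, if and only if the equation is not of Picard type. A single bound for the genus and the number of ends serves for all such algebraic $\mu$.

## 1. Introduction.

Every local solution of the equation
$$
y_{xx}=\frac12\Big(\frac1y+\frac1{y-1}+\frac1{y-x}\Big)y_x^2-\Big(\frac1x+\frac1{x-1}+\frac1{y-x}\Big)y_x+\frac{y(y-1)(y-x)}{2x^2(x-1)^2}\Big[(2\mu-1)^2+\frac{x(x-1)}{(y-x)^2}\Big] \tag{PVI$_\mu$}
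$$
continues meromorphically to the universal covering $\mathbb H$ of $\mathbb P^1\setminus\{0,1,\infty\}$. The loops along which it returns to itself form a subgroup of $\Gamma(2)$. The quotient of $\mathbb H$ by this subgroup is the *Riemann surface* of the solution.

The finite coverings obtained in this way are known. Mazzocco [Maz] showed that for $\mu\in\frac12+\mathbb Z$ the monodromy acts linearly on the constants $(\nu_1,\nu_2)$ of the Picard solutions. Rational constants give modular curves, of unbounded genus. For the other values of $\mu$ the algebraic solutions were classified in [DM] and [Maz], and for the general Painlevé VI equation in [LT].

Transcendental solutions can also have non-trivial topology. There are infinitely many solutions which are periodic along a given loop [IU], and infinitely many which are finitely branched at two critical points. The classification of finite orbits does not limit how many such coincidences can occur for one solution.

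We prove that the Picard case is the only source of unbounded topology (Theorem 2):

*If $\mu\notin\frac12+\mathbb Z$, the genus and the number of ends of the Riemann surfaces of all solutions of PVI$_\mu$ are bounded. The bound is an absolute constant for all $\mu$ outside a countable set of transcendental numbers.*

This contains the boundedness of the degrees of the algebraic solutions. It also shows that the Riemann surface of a transcendental solution has boundedly many finite branch points over $0,1,\infty$, although it has infinitely many sheets. The proof does not give the value of the constant. For the four-parameter equation we prove less: each non-Riccati solution has a Riemann surface of finite type (Theorem 1). In that family no bound independent of the parameters exists (Remark 1).

In Section 2 the problem is reduced to counting the trivalent vertices of a graph. In Section 3 we show that the monodromy data at these vertices have bounded height. We use the growth of Markoff maps, due to Bowditch [Bow] and developed in [TWZ], [MPT]; formula (3.3) is a form of the McShane identity as treated in those papers. In Sections 4 and 5 we study data which remain bounded along three different directions. Section 6 deals with the degenerate case in which two directions collide, and Section 7 completes the count.

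The closest earlier results concern fixed automorphisms or a fixed group. Abboud [Abb] proved, for certain parameters, that two loxodromic automorphisms of a Markoff surface without a common iterate do not share a Zariski dense set of periodic points. His work follows Dujardin–Favre [DF] and Cantat–Dujardin [CD]. From these papers we take the idea of comparing Green functions through points of small height. Here the group varies with the point, and points lying on curves must be counted too. The last step plays a bound for the height against a Lehmer-type inequality, as in [BMZ].

## 2. Monodromy data and the Farey tree.

Consider the cubic surface
$$X^2+Y^2+Z^2-XYZ=AX+BY+CZ+D. \tag{2.1}$$
A point $p=(X,Y,Z)$ of it determines numbers $X_v=X_{-v}$, indexed by the primitive vectors $v\in\mathbb Z^2$. They are defined by $X_{(1,0)}=X$, $X_{(0,1)}=Y$, $X_{(1,1)}=Z$ and
$$X_{v+w}+X_{v-w}=X_vX_w+A_{v+w}$$
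for every basis $(v,w)$. Here $A_v$ is $A$, $B$ or $C$, according to the class of $v$ modulo 2. We identify $(a,b)$ with $a/b$ and call the points of $\mathbb P^1(\mathbb R)$ *directions*.

We use two known descriptions of analytic continuation.

i) The branches of the non-Riccati solutions of a Painlevé VI equation correspond bijectively to the smooth points of a surface (2.1). Continuation is the action of $\Gamma(2)\subset PSL_2(\mathbb Z)$ on the indices $v$ (see [IIS], [CL]).

ii) Let $\mu\notin\frac12+\mathbb Z$ and $k=4\sin^2\pi\mu$, so that $k\ne4$. Leave aside a family of rational solutions, which exists for $\mu\in\mathbb Z$. Then the branches of the solutions of PVI$_\mu$ correspond bijectively to the *admissible* points of
$$S_k:\quad X^2+Y^2+Z^2-XYZ=k,$$
that is, those with at most one zero coordinate, taken up to changes of two signs. The whole group $PGL_2(\mathbb Z)$ acts on these classes, and continuation is the action of $\Gamma(2)$ (see [DM] and [Maz, Theorem 9]).

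**Theorem 1.** *The Riemann surface of every non-Riccati solution of every Painlevé VI equation has finitely generated fundamental group.*

**Theorem 2.** *Let $\mu\notin\frac12+\mathbb Z$. There is a constant $N(\mu)$ such that the Riemann surface of every solution of PVI$_\mu$ has first Betti number at most $N(\mu)$. One constant serves for all $\mu$ such that $\mu$ is rational or $\sin^2\pi\mu$ is transcendental.*

By the Gelfond–Schneider theorem, the last statement covers all algebraic $\mu\notin\frac12+\mathbb Z$.

The *Farey tree* has as vertices the triangles $\{v,w,v+w\}$; two of them are joined when they have a common side. Each vertex carries the triple $(X_v,X_w,X_{v+w})$. The *base vertex* is $\{\infty,0,1\}$. The triangles containing a rational direction $\sigma$ form a line, the *fan* of $\sigma$. An irrational direction corresponds to one end of the tree, and a rational direction to the two ends of its fan.

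Let $H(p)$ be the stabilizer of $p$, taken in $\Gamma(2)$ in case i) and in $PGL_2(\mathbb Z)$ in case ii). Vertices in the same $H(p)$-orbit are called *equivalent*. In case ii) this means that their triples agree up to order and changes of two signs.

**Definition.** The *core* $\mathcal T(p)$ is the union of the axes of the elements of infinite order of $H(p)$. It is a subtree without leaves. Its trivalent vertices are the *nodes* of $p$. The set of directions fixed by some element of infinite order of $H(p)$ is denoted by $\Lambda(p)$.

If there is a node, $H(p)$ is non-elementary and $\Lambda(p)$ has no isolated points.

The stabilizer of $p$ in $\Gamma(2)$ has index at most 12 in $H(p)$ and acts freely on the core. The quotient is a connected graph with valences 2 and 3, in which every edge lies on a reduced loop. Hence:

*If there are $N$ classes of nodes, the Riemann surface has first Betti number at most $6N+1$.*

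We call the vertex $\{\infty,n,n+1\}$ the *position* $n$ of the fan of $\infty$. It is an *exit* if the edge which leaves the fan there belongs to the core. In that case $\Lambda(p)$ meets $[n,n+1]$.

## 3. Growth of the monodromy data.

### 3.1. Escaping directions.

**Lemma 1.** *For a non-archimedean absolute value with $|A|,|B|,|C|,|D|\le1$, there is a real linear form $\ell$ such that $\log^+|X_v|=|\ell(v)|$ for all $v$.*

Proof. Take a triple with $|X|\ge|Y|\ge|Z|$ and $|X|>1$. If $|Y|<|X|$, equation (2.1) gives $|X|=|YZ|$. If $|Y|=|X|$, it gives $|Z|\le1$. So in every triple the largest of the three values of $\log^+$ is the sum of the other two.

The two roots $Z,Z'$ of (2.1) satisfy $Z+Z'=XY+C$ and $ZZ'=X^2+Y^2-AX-BY-D$. Therefore, when $|X|,|Y|>1$, exactly one of them has absolute value $|XY|$. The lemma follows by induction along the tree. QED

Now take any absolute value and any $M\ge\max(100,|A|,|B|,|C|,|D|)$. The cone spanned by a basis $(v,w)$ is *escaping* if
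$$|X_v|,|X_w|\ge M^2,\qquad |X_{v-w}|\le|X_vX_w|/M .$$
Then $|X_{v+w}/(X_vX_w)-1|\le2/M$. So the cones $(v,v+w)$ and $(v+w,w)$ are escaping too, and by induction
$$|X_{iv+jw}|\ge M^{i+j+1}. \tag{3.1}$$

A direction *escapes* if it is interior to a finite union of escaping cones. No direction in $\Lambda(p)$ escapes, since it is a limit of distinct $v$ with the same value of $|X_v|$. We write $\|p\|=\max(|X|,|Y|,|Z|)$ and measure distances between directions by angles.

**Lemma 2.** *For every $\epsilon>0$ there is an integer $c$, depending only on $\epsilon$, such that $\|p\|\le M^c$ whenever two non-escaping directions are at distance at least $\epsilon$.*

Proof. Otherwise there are counterexamples $p_n$ with $\log M_n=o(\log\|p_n\|)$. The limit of $|f(p_n)|^{1/\log\|p_n\|}$ along an ultrafilter is a non-archimedean multiplicative seminorm on polynomials $f$ in the coordinates and the parameters. Lemma 1 applies to it and gives a form $\ell\neq0$.

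Outside a short arc around $\ker\ell$, all directions are interior to a finite union of cones spanned by bases with $\ell(v),\ell(w)>0$. For these bases $|\ell(v-w)|<\ell(v)+\ell(w)$. Hence the cones are escaping for large $n$, a contradiction. QED

**Lemma 3.** *If $\Lambda(p)$ contains two directions at distance at least $\epsilon$, then for every absolute value*
$$\|p\|\le \big(M_0\max(1,|A|,|B|,|C|,|D|)\big)^c,$$
*with $M_0=100$ in the archimedean case and $M_0=1$ otherwise. In particular $p$ is integral over $\mathbb Z[A,B,C,D]$. If $p\in S_k$ and $k$ is algebraic, the Weil height $h(p)$ is bounded in terms of $\epsilon$ and $h(k)$.*

Proof. Apply Lemma 2. In the non-archimedean case, apply it to arbitrarily high powers of the absolute value. QED

Proof of Theorem 1. The three directions of a node cut $\mathbb P^1(\mathbb R)$ into three closed arcs, each of which meets $\Lambda(p)$. So Lemma 3 applies to the triple at every node, with a fixed $\epsilon$.

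All these triples lie in $F=\mathbb Q(A,B,C,D,X,Y,Z)$, which is finite over $\mathbb Q(A,B,C,D)$ if a node exists. By Noether normalization there are an integer $e\ge 1$ and algebraically independent $t=(t_1,\dots,t_d)$ such that $eA,\dots,eD$ are integral over $\mathbb Z[t]$.

Let $X_v$ occur at a node. By Lemma 3, $e^cX_v$ is integral over $\mathbb Z[t]$, and under every complex embedding of $F$ it is bounded by a fixed polynomial in $|t|$. The coefficients of its characteristic polynomial over $\mathbb Q(t)$ are thus integer polynomials of bounded degree and size. So only finitely many triples occur at nodes, and there are finitely many classes of nodes. QED

**Remark 1.** Take $A\ne0$, $B=C=0$, $X=2\cos(2\pi/N)$ and $D=4-AX$, with $N\geq3$. Then $X_{(n,1)}=2\cos(\theta+2\pi n/N)$ defines a point of (2.1). Choose $\theta\in\pi\mathbb Q$ so that these $N$ numbers are distinct and different from $\pm2$. The point is smooth, since singular points are fixed by $\Gamma(2)$. The parabolic element fixing $n$ acts with finite order on the conic $X_{(n,1)}=\mathrm{const}$. So the Riemann surface has at least $N$ punctures, although the equation is not of Picard type.

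### 3.2. Green functions and their expansions.

From now on we work on $S_k$ with $k\neq4$. We put
$$\kappa=4-k,\qquad X_v=\lambda_v+\lambda_v^{-1},\qquad \lambda=\lambda_{(1,0)},\qquad \zeta=\lambda^{-2},\qquad Y_n=X_{(n,1)} .$$
In an escaping cone choose $|\lambda_v|>1$. The equation of $S_k$ reads
$$\big(X_{v+w}-\lambda_v\lambda_w-\lambda_v^{-1}\lambda_w^{-1}\big)\big(X_{v+w}-\lambda_v\lambda_w^{-1}-\lambda_v^{-1}\lambda_w\big)=-\kappa,$$
and therefore
$$\log\big(\lambda_{v+w}/\lambda_v\lambda_w\big)=O\big(|X_{v+w}|^{-2}\big). \tag{3.2}$$

For a rational direction $\xi$ let $G_\xi=\big|\log|\lambda_\xi|\big|$. For an irrational direction with convergents $v_n$ let $G_\xi=\lim|v_n|^{-1}\log^+|X_{v_n}|$.

**Lemma 4.** *The limit is locally uniform on $\mathbb C^3$. The function $G_\xi$ is continuous, plurisubharmonic, and pluriharmonic where it is positive. It is positive where $\xi$ escapes.*

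Proof. Only irrational $\xi$ need an argument. On the open set $U$ where $\xi$ escapes, (3.1) and (3.2) give locally uniform convergence to a positive pluriharmonic function.

Fix a compact set, and take $M$ so large that $\infty$ does not escape on it. In the basis $(v_n,v_{n+1})$ the distance between $\xi$ and $\infty$ is bounded below. By Lemma 2, off $U$ the triple in this basis is bounded by some $R$ independent of $n$. Wherever this triple is bounded by $2R$ we have $\log^+|X_{v_j}|=O(|v_j|/|v_n|)$ for all $j\ge n$. The rest of the compact set is relatively compact in $U$. Hence the convergence is uniform, and the limit vanishes off $U$. QED

Suppose now that $X$ is bounded and $|Y_0|$ is large. All directions $s$ in a given bounded interval then escape. Put $\Phi(a/b)=b^{-1}\log\lambda_{(a,b)}$ for $b>0$, choosing the logarithms so that the second differences at the integers and the expressions (3.2) are small.

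Subdividing a Farey interval at $a/b$ changes the slopes of the chords of $\Phi$ by $O(b|X_{a/b}|^{-2})$, and these errors are summable. So $\Phi$ extends continuously to real $s$, and $\Phi''$ is a sum of point masses at the rationals. We normalize $G_s$ by a positive factor so that $G_s=\operatorname{Re}\Phi(s)$.

To find the mass at $v=(a,b)$, complete $v$ to a basis $(v,w)$. Then $X_{w+nv}=u\lambda_v^n+u'\lambda_v^{-n}$, and the equation of $S_k$ gives $uu'=1+\kappa/(X_v^2-4)$. The mass is $b\lim_n\log(\lambda_{w+nv}\lambda_{-w+nv}\lambda_v^{-2n})=b\log uu'$. Thus
$$\Phi''=\sum_{a/b}b\,\log\Big(1+\frac{\kappa}{X_{a/b}^2-4}\Big)\,\delta_{a/b}. \tag{3.3}$$

**Lemma 5.** *Consider a branch of a curve on which $Y_0\to\infty$ and $Y_1/Y_0\to\lambda_0\in\mathbb C^*$, and put $\zeta_0=\lambda_0^{-2}$. Let $g$ be positive and bounded on a bounded open interval $I$, and let $b$ be the least denominator of a fraction in $I$. Then*
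$$\int_I g\,\Phi''=\kappa\,b\,Y_0^{-2b}\Big(\sum_{a/b\in I}g(a/b)\,\zeta_0^a+o(1)\Big).$$
*The sum is non-zero in each of the following cases: $b>1$; $\zeta_0=1$; $|\zeta_0|=1$ and $g$ is strictly monotone.*

Proof. The formula follows from (3.3), because $X_{(a,b)}\sim\lambda_0^aY_0^b$. If $b>1$ the sum has one term. In the last case multiply the sum by $1-\zeta_0$. The largest coefficient is then the sum of the moduli of the others, and those all have the same sign. So the product can vanish only for $\zeta_0=1$, where the sum is positive. QED

We write $\Phi(s)=\alpha_s+s\beta_s$, where $\beta_s$ is the right derivative of $\Phi$. If the branch is defined over a field $K$, so are the Laurent expansions of $d\alpha_s$ and $d\beta_s$. Indeed, up to any given order they are integer combinations of $d\log\lambda_v$ and $d\log\lambda_w$, for Farey neighbours $v,w$ close to $s$.

On a conic $X=\lambda+\lambda^{-1}$ with $\zeta\ne1$ we use the coordinate $u$ defined by
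$$Y_n=u\lambda^n+\rho\,u^{-1}\lambda^{-n},\qquad \rho=1+\eta,\qquad\eta=\frac{\kappa}{X^2-4}. \tag{3.4}$$
Moving by $n$ positions along the fan multiplies $u$ by $\lambda^n$. The substitution $u\mapsto\rho/u$ exchanges the directions $s$ and $-s$.

Let $P(s)=P(s;\zeta)$ be the piecewise linear function of $s$ which interpolates the values $P(n)=\zeta^n$ at the integers. Solving $\lambda_{(n,1)}+\lambda_{(n,1)}^{-1}=Y_n$ and using (3.3), we obtain
$$\Phi(s;u)=\log u+s\log\lambda+\sum_{N\ge1}m_N(s)\,u^{-2N}. \tag{3.5}$$
The $m_N(s)$ are polynomials in $\eta,\zeta^{\pm1}$. They satisfy $m_N(s+1)=\zeta^Nm_N(s)$ and
$$m_1=\eta P(s),\qquad m_2=\eta P(2s)-\tfrac12\eta^2P(s;\zeta^2),\qquad m_N=\eta P(Ns)+O(\eta^2). \tag{3.6}$$

**Lemma 6.** *Fix $k$, $s$ and $s'$. Suppose that for infinitely many $\lambda$ there is a number $w$ such that $\Phi(s;u)-\Phi(s';wu)$ does not depend on $u$. Then $s-s'\in\mathbb Z$, and $w=\pm\lambda^{s-s'}$ for all but finitely many of these $\lambda$.*

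Proof. The rational function $\eta\, m_2/m_1^2$ of $\zeta$ is the same for $s$ and $s'$. Let $t$ be the fractional part of $s$. The limit of this function at $\zeta=0$ is $\max(1-2t,0)/(1-t)^2$. If $t>0$, its limit at $\zeta=\infty$ is $\max(2t-1,0)/t^2$. These values determine $t$. Finally $w^2=P(s')/P(s)$. QED

## 4. Sequences of points of small height.

In Sections 4–6 the points $p_m\in S_{k_m}$ are admissible and have nodes. We work in one of two settings.

(I) All $k_m$ are equal to one algebraic number $k\ne4$. We put $K=\overline{\mathbb Q}$.

(II) The $k_m=4\sin^2\pi\mu_m$ are pairwise distinct, with $\mu_m\in\mathbb Q$. We let $K$ be an algebraic closure of the field of rational functions $\mathbb Q(k)$.

In both settings $h(k_m)$ is bounded, and the $p_m$ are algebraic by Lemma 3.

Let $z_m$ be a tuple of algebraic numbers, consisting of $p_m$ and possibly some auxiliary coordinates. After passing to a subsequence, $z_m$ is *generic* in an irreducible variety $\mathcal V$ over $\overline{\mathbb Q}$, meaning that every proper subvariety contains only finitely many terms. Let $V$ be $\mathcal V$ itself in setting (I), and a component over $K$ of the generic fibre of $k$ in setting (II). We also say that $z_m$ is generic in $V$.

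**Definition.** A function $G$, given on the complex points of all the conjugates of $\mathcal V$, is *null* if it is a locally uniform limit
$$G=\lim_j\ d_j^{-1}\log\max\big(1,|f_{j1}|,\dots,|f_{jr}|\big),\qquad d_j\to\infty,$$
with the following properties. The $f_{ji}$ are polynomials over $\mathbb Q$ of degree $O(d_j)$ in a fixed finite set of regular functions, and
$$\limsup_m h\big(f_{ji}(z_m)\big)=o(d_j).$$

Replacing the $f_{ji}$ by powers, we can give finitely many null functions the same sequence $d_j$. Hence maxima and positive linear combinations of null functions are null.

**Lemma 7.** *Let $d=\dim\mathcal V$. If $G_0,\dots,G_d$ are null, then $G_0\,dd^cG_1\wedge\dots\wedge dd^cG_d=0$.*

Proof. At stage $j$ each $G_i$ is defined by a map $(1:f_{j1}:\dots:f_{jr})$ to a projective space. On a projective model of $\mathcal V$ where these maps are regular, let $\overline L_i$ be the pull-back of $\mathcal O(1)$ with its standard adelic metric. Put $\overline L=\sum\overline L_i$. It is the pull-back of $\mathcal O(1)$ under the Segre map, and its geometric degree is $O(d_j^d)$.

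Zhang's inequality [Zh2, Theorem 1.10] says that the height of a projective variety of dimension $d$ is at most $d+1$ times the product of its degree and the essential minimum of the height on it. Applied to the image of the Segre map, it gives $\overline L^{d+1}=o(d_j^{d+1})$. If the image has smaller dimension, this intersection number is zero.

The $\overline L_i$ are nef, so all their mixed intersection numbers lie between $0$ and $\overline L^{d+1}$. Compute $\overline L_0\cdots\overline L_d$ with the section $1$ of $L_0$, which has norm at most 1 everywhere. The result is a sum of non-negative terms. Among them are the archimedean integrals, with weights depending only on a field of definition of $\mathcal V$. Divide by $d_j^{d+1}$ and use the continuity of Monge–Ampère measures under locally uniform limits. QED

By Fubini's theorem, Lemma 7 can be *sliced*. Suppose that $\mathcal V$ dominates a variety of dimension $b$, and that $b$ null functions are pulled back from it. Then the lemma holds on almost every fibre, with respect to the Monge–Ampère measure of these $b$ functions. We only use countably many null functions at a time.

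In setting (II) the Green function of the segment $[0,4]$ in the variable $k$ is null, by means of the Chebyshev polynomials. So Lemma 7 holds on $V$ for all embeddings $K\to\mathbb C$ which send $k$ into a certain subset of full measure of $(0,4)$. We call these embeddings *good*. In setting (I) all embeddings are good. Analytic statements below refer to good embeddings.

**Lemma 8.** *Consider a punctured disc in a curve on which Lemma 7 holds. Let $G$ be null, positive and harmonic on it. Let $G'$ be null, and harmonic where it is positive. Then $G'=cG$ on the disc, for a constant $c\ge0$.*

Proof. Suppose $G'/G$ is not locally constant where it is positive. Then for some rational $r>0$ the Laplacian of the positive function $\max(G,rG')$ is non-zero. This contradicts Lemma 7. A continuous function on a connected set which is locally constant wherever it is non-zero is constant. QED

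**Lemma 9.** *Let $a_i\in K$ and $r_i\in\mathbb R$. If $\sum r_ia_i=0$ under every good embedding, then $\sum\partial(r_i)a_i=0$ for every $\mathbb Q$-linear map $\partial:\mathbb R\to\mathbb Q$.*

Proof. The good embeddings define an injective map from $\mathbb C\otimes_{\mathbb Q}K$ to a product of copies of $\mathbb C$. In setting (I) this is the linear independence of embeddings. In setting (II) it holds because they give a Zariski dense set of complex points on every curve over $\mathbb Q$ which is finite over the $k$-line. So $\sum r_i\otimes a_i=0$. QED

Applied coefficient by coefficient, Lemma 9 also holds for functions and series defined over $K$.

Suppose that two vertices of the fan of $\infty$, at distance $n$, carry triples of bounded height. If $\zeta\ne1$, one of the two coefficients in $Y_j=u\lambda^j+u'\lambda^{-j}$ is non-zero, by admissibility. It has bounded height at both vertices. Hence
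$$h(\lambda)=O(1/n), \tag{4.1}$$
and this is trivially true for $\zeta=1$.

**Lemma 10.** *Let $\xi\ne\xi'$ be limits of points of $\Lambda(p_m)$. Then $G_\xi$ is null. If $\xi$ is rational, then $h(\lambda_\xi(p_m))\to0$.*

Proof. Let $\xi$ be irrational. For large $n$, the distance between $\xi$ and $\xi'$ in the basis $(v_n,v_{n+1})$ is bounded below independently of $n$. By Lemma 3, $\limsup_m h(X_{v_n}(p_m))=O(1)$.

Let $\xi$ be rational, say $\xi=\infty$. Since $\Lambda(p_m)$ has no isolated points, it meets an interval $[n_m,n_m+1]$ with $|n_m|\to\infty$. By Lemma 3 the triples at the positions $0$ and $n_m$ have bounded height, and (4.1) applies. Now take $f_j=\lambda^j+\lambda^{-j}$ and $d_j=j$. QED

We shall also use the Bogomolov theorem for tori [Zh1, Theorem 6.2]: a subvariety of a torus which contains a generic sequence of height tending to zero is a translate of a subtorus by a torsion point.

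## 5. Points with three limit directions.

**Proposition 1.** *Let $p_m$ be generic in a variety $V$ of positive dimension. Let $\Lambda$ be a set of at least three directions, each a limit of points of $\Lambda(p_m)$. Then, after a change of basis, $X$ is constant and $\zeta$ is a root of unity of some order $N\ge2$. Any two finite points $s,s'\in\Lambda$ satisfy $s'\equiv s\pmod N$, or else $N=2$ and $s'\equiv-s\pmod2$.*

Proof. By Lemma 10 the functions $G_\xi$, $\xi\in\Lambda$, are null.

*Step 1: $V$ is a curve.* Suppose $V=S_k$. Choose a basis in which $\Lambda$ contains finite points $s_1<s_2<s_3$. In the region of the expansion (3.5) the functions $G_i=G_{s_i}$ are positive and pluriharmonic.

We claim that $\partial\log(G_1/G_2)\wedge\partial\log(G_3/G_2)=0$, where $\partial$ is the holomorphic differential. Otherwise we find a point, and rational $r_1,r_3>0$, such that $r_1G_1-G_2$ and $r_3G_3-G_2$ are the real parts of holomorphic coordinates centred at that point. Then $\max(r_1G_1,G_2,r_3G_3)$ is positive there and has non-zero Monge–Ampère measure. This contradicts Lemma 7.

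On an open set write $\partial G_2=a\,\partial G_1+b\,\partial G_3$, with $a,b$ holomorphic. The claim says that $G_2=aG_1+bG_3$. Applying $\bar\partial$ and conjugating, we see that $a$ and $b$ are real, hence constant. By (3.5), $a+b=1$ and $as_1+bs_3=s_2$.

Therefore $a\Phi(s_1)+b\Phi(s_3)-\Phi(s_2)$ is constant. This expression equals $\int g\Phi''$, for a tent function $g>0$ on $(s_1,s_3)$. On a conic with general $\lambda$ this contradicts Lemma 5.

*Step 2: some $X_v$ is constant on $V$.* Let $Q$ be a point at infinity of the normalization of $V$. By Lemma 1, the order of the pole of $X_v$ at $Q$ is $n_Q|\det(\sigma_Q,v)|$, for an integer $n_Q>0$ and a primitive vector $\sigma_Q$. We call $\sigma_Q$ the *slope* of $Q$. If there is only one slope $\sigma$, then $X_\sigma$ has no poles and we are done. So assume that there are at least two slopes. Then no $X_v$ is constant.

Fix $Q$ and choose the basis so that $\sigma_Q=\infty$. The function $G_\infty$ is bounded near $Q$ and does not vanish identically there. By Lemma 8, $\infty\notin\Lambda$. Thus no slope belongs to $\Lambda$.

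Take $s_1<s_2<s_3$ in $\Lambda$. By Lemma 8 the three functions $G_{s_i}$ coincide near $Q$. In the notation of Lemma 5 this gives
$$|\lambda_0|=1,\qquad d\Phi(s_1)=d\Phi(s_2)=d\Phi(s_3). \tag{5.1}$$
We make three observations.

a) Distinct slopes $\sigma$ give non-proportional vectors $\big(|\det(\sigma,(s_i,1))|\big)_{i=1,2,3}$. Indeed, two linear forms which agree up to sign in three directions agree up to one sign.

b) Some $s_i$ is irrational. Otherwise (5.1) says that suitable powers of the three $\lambda_{s_i}$ are proportional. Then the polar divisors of the $X_{s_i}$ are proportional, contrary to a).

c) If $s_i$ is irrational, then $d\beta_{s_i}\ne0$. Otherwise, for $j\ne i$, (5.1) shows that $\Phi(s_j)-\alpha_{s_i}-s_j\beta_{s_i}$ is constant. This is the integral of $|s-s_j|\,\Phi''$ between $s_i$ and $s_j$, so Lemma 5 is contradicted.

We now treat the two settings separately.

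*Setting (I).* Consider the maxima of finitely many non-negative rational combinations of $G_{s_1},G_{s_2},G_{s_3}$. They are null. Let $F$ be a real linear combination of them. Near each point at infinity $F$ is a constant multiple of $G_{s_1}$, so it has a real polar divisor $\Delta$.

Suppose $\deg\Delta=0$. Form the corresponding combination of the bundles $d_j^{-1}\overline L$ from the proof of Lemma 7, changing the coefficients by $o(1)$ so that its degree is exactly zero. By that proof, its arithmetic self-intersection tends to zero.

By the Faltings–Hriljac formula ([Fal], [Hri]; see [Bos] for metrics of finite energy), minus this self-intersection is a sum of non-negative terms. They include fixed positive multiples of the Néron–Tate height of the divisor and of the energies of the archimedean curvature forms. In the limit, $\Delta$ has Néron–Tate height zero and $F$ is harmonic on the affine curve.

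The functions $F$ include the positive part of every rational linear form in the $G_{s_i}$. By a), we can therefore take for $\Delta$ any real combination of the divisors $\sum_{\sigma_{Q'}=\sigma}n_{Q'}Q'$. As there are two slopes, we can take $\Delta$ integral, of degree zero, with a non-zero coefficient at $Q$.

Then $\Delta$ is torsion. So a multiple of $F$ equals $\log|f|$ up to a constant, with $f\in K(V)$. Hence $d\Phi(s_i)=r\,df/f$ near $Q$, and $r\in\mathbb Q$ by comparison of residues. Lemma 9 gives $d\beta_{s_i}=0$ for irrational $s_i$. This contradicts b) and c).

*Setting (II).* By (5.1) the integral of $\Phi''$ against the tent function is constant. Lemma 5 gives a fixed non-trivial polynomial equation for $\zeta_0$ under every good embedding. So $\zeta_0$ is an algebraic number, and $\zeta_0\ne1$.

Choose a $\mathbb Q$-linear map $\partial:\mathbb R\to\mathbb Q$ with $\partial(1)=0$ and with the $c_i=\partial(s_i)$ not all zero. By Lemma 9,
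$$c_1\,d\beta_{s_1}=c_2\,d\beta_{s_2}=c_3\,d\beta_{s_3}. \tag{5.2}$$
By c), all $c_i$ are non-zero.

The equation $\Phi(s_1)-\Phi(s_2)=(s_1-s_2)\log\lambda_0$ determines $\lambda$ as a power series in $u^{-2}$ whose coefficients are polynomials in $\kappa$:
$$\log(\lambda/\lambda_0)=\frac{\kappa}{\zeta_0+\zeta_0^{-1}-2}\sum_{N\geq 1} b_Nu^{-2N}+O(\kappa^2).$$
The identities (5.1) and (5.2) hold for infinitely many $\kappa$ with the same $\lambda_0$, so they hold identically in $\kappa$. By (3.6), their linear terms say that the two numbers
$$P(Ns_i)+b_Ns_i,\qquad c_i\big(NP'(Ns_i)+b_N\big)$$
do not depend on $i$. Here $P=P(\,\cdot\,;\zeta_0)$.

Since $|P|\le1$, the first condition shows that $b_N$ is bounded. Since $|P'|=|\zeta_0-1|$, the second shows that the $|c_i|$ are equal. Thus $c_i=c_j$ for some $i\ne j$, and then $\zeta_0^{e(N)}=1$ for all $N$, where $e(N)=\lfloor Ns_i\rfloor-\lfloor Ns_j\rfloor$.

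We have $|e(2N)-2e(N)|\le1$ and $\zeta_0\ne1$, so $e(2N)=2e(N)$. It follows that $s_i-s_j=e(1)$ and $\zeta_0^{s_i-s_j}=1$. But then the constant $\lambda=\lambda_0$ solves $\Phi(s_i)-\Phi(s_j)=(s_i-s_j)\log\lambda_0$, whose solution is unique. So $X$ is constant, a contradiction.

*Step 3: the conic.* Choose the basis so that $X$ is constant on $V$. Let $s\ne s'$ be finite points of $\Lambda$. By Lemma 8, $G_s=G_{s'}$ near a point at infinity.

If $X=\pm2$, then $Y_n=(\pm1)^n(Y_0+n\sqrt{-\kappa})$. The coefficient of $Y_0^{-1}$ in $\Phi(s)$ is $s\sqrt{-\kappa}$, which forces $s=s'$. So $\zeta\ne1$. We choose $\lambda$ so that $u\to\infty$, and obtain
$$|\zeta|=1,\qquad P(s)=P(s').$$
In particular $\zeta$ is an algebraic number. We show that it is a root of unity.

If $s=a/b$ and $s'=a'/b'$ are rational, then $\lambda_s^{1/b}/\lambda_{s'}^{1/b'}=\lambda^{s-s'}$ on $V$. By Lemma 10 this number has height zero.

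Let $s=n+t$ be irrational and $s'=n'+t'$, with $0\le t,t'<1$. From $|P(s)|^2=1-t(1-t)|1-\zeta|^2$ we get $t'=t$ or $t'=1-t$. Lemma 9 then gives $\zeta^n=\pm\zeta^{n'}$. Moreover $n\ne n'$, since $P$ is injective on $[n,n+1]$.

Finally, choose a good embedding with $\zeta=e^{2\pi i/N}$. For $N\ge3$, $P$ runs once around a regular $N$-gon in each period. For $N=2$ it runs back and forth along a segment. The stated congruences follow. QED

In the situation of Proposition 1, let $H_0$ be the group generated by $s\mapsto s+N$ if $N\ge3$, and by the reflections $s\mapsto-s$ and $s\mapsto2-s$ if $N=2$. By (3.4) it acts on the conic by changes of two signs. So $H_0\subset H(p_m)$.

## 6. Long fans.

**Proposition 2.** *Let $p_m$ be generic in a variety $V$ of positive dimension, with the numbers $X(p_m)$ pairwise distinct. Suppose that the fan of $\infty$ has exits at the positions $-n'_m$, $0$, $n_m$, where $n_m,n'_m\to\infty$. Then $h(\lambda)=O(1/n_m)$, and along a subsequence one of the following holds.*

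*a) $\lambda^{n_m}=\pm\lambda^j$ for a fixed integer $j$.*

*b) $Y_l(p_m)=0$ for a fixed integer $l$.*

*c) The points $(p_m,\lambda,\lambda^{n_m})$ are generic in a curve over $K$, on which $\lambda$ is non-constant and whose image in $\mathbb G_m^2$ is not a translate of a subtorus.*

The proof occupies this section. We drop the index $m$.

Let $q_1,q_2,q_3$ be the triples at the three exits, and $u_1,u_2,u_3$ their coordinates (3.4). Thus $u_1=\lambda^{-n'}u_2$ and $u_3=wu_2$, where $w=\lambda^n$. Each $\Lambda(q_i)$ contains a point tending to $\infty$ and a point of $[0,1]$, which we may suppose to converge to some $s_i$.

By Lemma 3 and (4.1), $(n+n')h(\lambda)$ is bounded. By Lemma 10 the functions $\big|\log|\lambda|\big|$ and $G_i=G_{s_i}(q_i)$ are null. We let $W$ be the variety over $K$ in which $\lambda$ and the $u_i$ under consideration are generic.

We record the behaviour at infinity on a curve along which $\lambda$ is constant, with $|\lambda|=1$ and $\zeta\neq\pm1$. Suppose that $q_i\to\infty$ at a point $Q$. Put $\varepsilon_i=1$ if $u_i\to\infty$ and $\varepsilon_i=-1$ if $u_i\to0$. By Lemma 8 we can write $G_i=r_i\log|z|$ with $r_i>0$, where $1/z$ is a local coordinate independent of $i$. Put $L=\frac12\log|\rho|$. Then (3.5) and the symmetry $u\mapsto\rho/u$ give
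$$\log|u_i|-L=\varepsilon_i(G_i-L)+o(1), \tag{6.1}$$
$$\log u_i=\varepsilon_ir_i\log z+\mathrm{const}+c_iz^{-2r_i}+\dots,\qquad c_i\ne0. \tag{6.2}$$

### 6.1. The case $\lambda\in K$.

This case occurs only in setting (II). Write $k=2-\nu-\nu^{-1}$. By the Bogomolov theorem $(\nu,\lambda)$ lies on a torsion translate of a subtorus. So $\lambda$ and $w$ are roots of unity along the sequence. We use only $u_2$ and $u_3$, and prove a). If $\rho=0$, we choose $\lambda$ so that the points lie on the line $Y_n=u\lambda^n$.

Suppose $w\in K$. By the same theorem, a power of $w$ is a monomial in $\zeta$. By Lemma 8 and (3.6), $w^2=P(s_3)/P(s_2)$. This quotient therefore has no zeros or poles in $\mathbb C^*$. Hence $s_3-s_2\in\mathbb Z$, which gives a).

Suppose $w\notin K$. If $\dim W=2$, slice by $u_2=\mathrm{const}$. In either case we get a curve on which $w$ is non-constant and $\big|\log|w|\big|$ is null. At a point where $q_i\to\infty$, Lemma 8 shows that $\log|w|$ is a non-zero multiple of $G_i$. So $d\Phi(s_i)$ is a rational multiple of $dw/w$.

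If the other coordinate were constant, this would contradict (6.2). So $W$ is a curve, and both $u_2$ and $u_3$ vary on it. Since $m_1'\ne0$, Lemma 9 shows that $s_2$ and $s_3$ are rational. Then $G_2$ and $G_3$ are positive on dense sets. By Lemma 8, $q_2$ and $q_3$ tend to infinity at the same points.

At such a point $\varepsilon_2=\varepsilon_3$. This is clear if $\rho=0$, and otherwise it follows from (6.1) once we know that $L\ne0$. Now $\rho$ is real and different from 1. The equality $\rho=-1$ would give $X^2=2+k/2$, whereas $X(p_m)$ is an algebraic integer and $k_m/2$ is not one for large $m$.

As $w$ has a zero or a pole at the point, $r_2\ne r_3$. By (6.2), $dw/w$ is then not a constant multiple of $dz/z$. This is a contradiction.

### 6.2. The limit $\lambda\to\pm1$.

From now on $\lambda$ is non-constant on $W$. If $|\lambda|=1$ and $G_i=0$, then $q_i$ is bounded, by Lemmas 2 and 4. As $\lambda\to\pm1$ we have $\rho\to\infty$, because $k\ne4$. Since $Y_0=u+\rho/u$, it follows that
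$$-u_i^2/\rho\to1\quad\text{as }\lambda\to\pm1,\text{ uniformly on }\{|\lambda|=1,\ G_i=0\}. \tag{6.3}$$

**Lemma 11.** *Let $f$ be a monomial in the ratios $u_i/u_j$. If $(\lambda,f)$ maps $W$ to a translate of a one-dimensional subtorus, then $f=\pm\lambda^j$ for an integer $j$.*

Proof. Parametrize the translate by $\lambda=t^a$, $f=ct^b$, with $a>0$ and $b$ coprime. Complete $\lambda$ to a transcendence basis by some of the $u_i$. The Monge–Ampère measure of the corresponding null functions projects to a non-zero uniform measure on the circle $|t|=1$. By Lemma 7 all the $G_i$ vanish on its support.

So (6.3) gives $c^2t^{2b}=1$ whenever $t^{2a}=1$. Hence $c^2=1$ and $a=1$. QED

**Lemma 12.** *Let $\Psi=\sum e_i\log|u_i|$, with real $e_i$ of sum zero, and suppose that $|\Psi|$ is null. Then $\sum e_i\,du_i/u_i$ vanishes along the fibres of $\lambda$ on $W$.*

Proof. Choose a transcendence basis as in the previous proof, omit one of its coordinates $u_i$, and slice by the remaining members. The slices are curves, and as the omitted coordinate varies their tangents span the tangent spaces of the fibres. So it is enough to show that $\Psi$ is constant on the components of a generic slice. This is a condition on the divisors of the $u_i$. The slicing measure charges no algebraic hypersurface, so we may take a slice on which Lemma 7 holds, with $|\lambda|=1$ and $\lambda$ close to 1.

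Suppose $\Psi$ is not constant on a component. It is harmonic with logarithmic poles, so its flux through each regular level is non-zero. The set $\{\Psi=0\}$ is the support of $dd^c|\Psi|$, so all the $G_i$ vanish on it. By (6.3), in a neighbourhood of this set $\Psi$ is the real part of the single-valued function $\frac12\sum e_i\log(-u_i^2/\rho)$. The flux through a level close to zero therefore vanishes, a contradiction. QED

Suppose that $nh(\lambda)\to0$ along a subsequence. Then $\big|\log|w|\big|$ is null, and by Lemma 12 $w$ is algebraic over $K(\lambda)$. The Bogomolov theorem, applied to $(\lambda,w)$ or to $(\nu,\lambda,w)$, shows that Lemma 11 applies. This gives a).

If $n'h(\lambda)\to0$, the same argument shows that $\lambda$ is a root of unity. Then $nh(\lambda)=0$, and a) holds again.

### 6.3. Three exits at comparable distances.

It remains to treat the case where $nh(\lambda)$ and $n'h(\lambda)$ are bounded below. We may assume that
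$$e_1=\lim\frac{n}{n+n'}\in(0,1),\qquad\text{and we put}\quad e_2=-1,\quad e_3=1-e_1 .$$
The heights of the monomials $(u_1/u_2)^{\lfloor de_1\rfloor}(u_3/u_2)^{\lfloor de_3\rfloor}$ have an upper limit bounded independently of $d$. Hence $|\Psi|$ is null for $\Psi=\sum e_i\log|u_i|$. By Lemma 12,
$$e_1\log u_1-\log u_2+e_3\log u_3\ \text{ is locally constant on the fibres of }\lambda. \tag{6.4}$$
In particular the fibres have dimension at most two. We use only general fibres over $|\lambda|=1$ on which Lemma 7 holds. On them $\Psi=0$, by that lemma.

*Fibres of dimension zero.* Then $W$ is a curve, and Lemma 11 gives a) or c).

*Fibres of dimension two.* Slice further by $u_2=\mathrm{const}$, and consider a point where $u_1\to\infty$ and $u_3\to0$. By (6.2) and (6.4), $r_1=r_3$ and $e_1=e_3$. So $\Phi(s_1;u_1)-\Phi(-s_3;\rho/u_3)$ is constant on the slice. The coefficient $m_1$ then determines $(u_1u_3)^2$ in terms of $\lambda$.

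But $u_1u_3/u_2^2$ takes finitely many values on a fibre, and $u_2$ ranges over a set of full measure for the non-atomic measure $dd^cG_2$. So this case is impossible.

*Fibres of dimension one.* Let $Q$ be a point at infinity of a fibre, with $\lambda$ close to 1. Let $I$ be the set of indices for which $q_i\to\infty$ at $Q$. For $i\notin I$, Lemma 8 gives $G_i=0$ near $Q$, so $\log|u_i|-L$ is small by (6.3).

Substitute (6.1) in $\Psi=0$. As $L$ is large, the constant term gives $\sum_{i\in I}e_i\varepsilon_i=0$. So $Q$ is of one of two kinds.

1. $I=\{1,2,3\}$ and the three signs are equal. Then $r_2=e_1r_1+e_3r_3$. If the $r_i$ were not all equal, the least would occur once, and its term in (6.2) could not cancel in (6.4). So they are equal, and $w$ is finite and non-zero at $Q$.

2. $I=\{1,3\}$, $e_1=e_3=\frac12$, $\varepsilon_1=-\varepsilon_3$ and $r_1=r_3$.

If all points are of the first kind, $w$ is locally constant on the fibres. Then Lemma 6 gives a).

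Suppose that there is a point $Q$ of the second kind. The monomial $u_1u_3/u_2^2=\lambda^{n-n'}$ is algebraic over $K(\lambda)$, and its height tends to zero. By the Bogomolov theorem and Lemma 11,
$$u_1u_3=\pm\lambda^ju_2^2. \tag{6.5}$$

Assume first that $u_2$ is locally constant on the fibres. Lemma 6, applied to $u_1$ and $\rho/u_3$, shows that $u_1u_3/\rho$ is a power of $\lambda$ up to sign. By (6.5) so is $u_2^2/\rho$. Using (6.3) at $\lambda=1$ and at $\lambda=-1$, we get $u_2^2=-\rho\lambda^{-2l}$ for an integer $l$. This says that $Y_l=0$, which is b).

We finish by showing that $u_2$ cannot vary on the fibres. If it does, then $s_2$ is irrational, because $G_2$ vanishes near $Q$. Also $q_2\to\infty$ at some point $Q'$, which must be of the first kind. Using the symmetry $u\mapsto\rho/(\lambda u)$, $s\mapsto1-s$, we may assume that the three $u_i$ tend to $\infty$ at $Q'$.

Let $\omega_i$ be the value of $(u_2/u_i)^2$ at $Q'$. It is algebraic over $K(\lambda)$, and $|\omega_i|=1$ for $|\lambda|=1$ by (6.1). By (6.5), $\omega_1\omega_3=\zeta^j$. Inverting (3.5), with a suitable common variable $z\sim u_2$, we have
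$$\log u_i=\log z+\mathrm{const}-m_1(s_i)\,\omega_iz^{-2}-\big(m_2+2m_1^2\big)(s_i)\,\omega_i^2z^{-4}+\dots$$
The terms in $z^{-2}$ of (6.4) give
$$\omega_1P(s_1)+\omega_3P(s_3)=2P(s_2),\qquad P(s_i)=1+s_i(\zeta-1).$$

By Lemma 9 there are rational numbers $a_1,a_3$ with $a_1\omega_1+a_3\omega_3=2$. Since $|\omega_1|=|\omega_3|=1$, one of them is constant, say $\omega_1$. Putting $\zeta=1$ in the displayed identity gives $\omega_1+\omega_1^{-1}=2$, so $\omega_1=1$. Thus $P(s_1)+P(s'_3)=2P(s_2)$, where $s'_3=s_3+j$. These Laurent polynomials have non-negative coefficients. Hence $s'_3\in[0,1]$ and $s_1+s'_3=2s_2$.

By (3.6), the terms in $z^{-4}$ of (6.4) now give
$$(1-\zeta)^2\Big(c\,\eta+2\big(s_1^2+s_3'^2-2s_2^2\big)\eta^2\Big)=0,$$
where $c$ is a real constant. As $\eta$ is not constant, $s_1=s'_3=s_2$. Together with $\omega_1=1$, this gives $u_1=\pm u_2$ near $Q'$, and hence on $W$. But at $Q$ the triple $q_1$ tends to infinity and $q_2$ does not. This contradiction proves Proposition 2. QED

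## 7. The bound for the number of nodes.

**Definition.** A node is *$R$-deep* if it lies on a segment of the core whose vertices are pairwise inequivalent, and which contains at least $R$ nodes on each side of it. A point is $R$-deep if its base vertex is an $R$-deep node.

Suppose that an orbit contains at most $N$ points which are $R$-deep. Then every simple path in the quotient of the core by $H(p)$ contains at most $N+2R$ nodes. The valence is at most 3 at the nodes and at most 2 elsewhere, so there are at most $3\cdot2^{N+2R}$ classes of nodes. It is therefore enough to bound the number of deep points in an orbit.

**Proposition 3.** *In setting (I) or (II), let $p_m$ be $m$-deep and generic in a variety $V$ of positive dimension. Then, after passing to a subsequence and making a fixed change of basis, there are $n_m\to\infty$ such that $h(\lambda)=O(1/n_m)$ and case c) of Proposition 2 holds.*

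Proof. We may assume that the cores converge, on every finite part of the Farey tree, to a subtree $\mathcal T$. It has no leaves and has a trivalent vertex. Let $\Lambda$ be the set of directions of its ends. They are limits of points of $\Lambda(p_m)$, and there are at least two of them.

*The shape of $\mathcal T$.* If $\Lambda$ has two points, let $H_0$ be trivial. Then $\mathcal T$ has three or four ends, so at most one of them does not belong to a fan entirely contained in $\mathcal T$.

If $\Lambda$ has more than two points, Proposition 1 applies, and we take the group $H_0$ defined after it. It preserves $\mathcal T$ and acts cocompactly on the fan of the direction $\sigma$ for which $X_\sigma$ is constant. The set $\Lambda\setminus\{\sigma\}$ is one $H_0$-orbit. So the remaining ends form either one $H_0$-orbit, or two orbits represented by the two ends of one fan.

In both cases there is a finite subtree $B$ with the following properties. The set $H_0B$ contains all the trivalent vertices of $\mathcal T$. Its complement in $\mathcal T$ is a union of rays. Of any two rays which are not $H_0$-equivalent, at least one lies on a fan entirely contained in $\mathcal T$, and this fan has finitely many exits in $\mathcal T$.

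*The choice of a fan.* For large $m$ take the segment in the definition of an $m$-deep node. At most $|B|$ of its vertices lie in $H(p_m)B$. On each side of the base vertex, take the first node outside $H(p_m)B$, and the part of the segment which leads to it from the last preceding vertex in $H(p_m)B$.

Move these two parts by elements of $H(p_m)$ so that they start in $B$. They start along two of the rays. These rays are not $H_0$-equivalent, because the vertices of the segment are inequivalent. So one of the two parts starts along a fan contained in $\mathcal T$. Change the basis so that this is the fan of $\infty$, the part runs in the positive direction, and position $0$ is an exit.

The part ends at a node, so it reaches an exit of the fan. The first such exit has position $n_m\to\infty$ and lies outside $H(p_m)B$.

There are also exits at positions $-n'_m\to-\infty$. Indeed, any given edge of the fan lies on an axis for large $m$. Either this axis leaves the fan further along in the negative direction, or $H(p_m)$ contains a translation of the fan and the exits are periodic.

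*The hypothesis on $X$.* Suppose $X(p_m)$ is constant along a subsequence. By (4.1), $\lambda$ is a root of unity. If $\zeta\neq1$, a fixed translation of the fan lies in all the $H(p_m)$, and the fan has infinitely many exits in $\mathcal T$. If $\zeta=1$, then $Y_{n_m}=\pm(Y_0+n_m\sqrt{-\kappa})$ has unbounded height, contrary to Lemma 3. So we may assume that the $X(p_m)$ are distinct, and Proposition 2 applies.

*Exclusion of a).* In this case the translation by $n_m-j$ belongs to $H(p_m)$. So position $j$ is an exit for all $m$, and is a trivalent vertex of $\mathcal T$. Then position $n_m$ lies in $H(p_m)B$, which is false.

*Exclusion of b).* In this case a fixed parabolic element with fixed point $l$ lies in all the $H(p_m)$, so $\Lambda$ is infinite. The direction $\sigma$ above is the only slope of the curve $V$, hence $\sigma=l$, and the order $N$ of Proposition 1 is 2. Then $H_0$ contains the reflection $s\mapsto2l-s$, which exchanges the two ends of the fan of $\infty$. So all the rays are $H_0$-equivalent, which is false. QED

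Case c) may have infinitely many solutions, but few of them can lie in one orbit. To see this we use two theorems.

The first is the relative Lehmer bound of Delsinne [Del], which extends [AD]. If $\lambda,\lambda'$ are multiplicatively independent algebraic numbers, then $h(\lambda)+h(\lambda')\ge c(\epsilon)\,\omega^{-1-\epsilon}$, where $\omega$ is the least degree of a curve over $\mathbb Q^{ab}$ through $(\lambda,\lambda')$. Put $d=[\mathbb Q^{ab}(\lambda,\lambda'):\mathbb Q^{ab}]$. Since $\omega\le2\sqrt d$, there is an absolute $c>0$ with
$$h(\lambda)+h(\lambda')\ge c\,d^{-2/3}. \tag{7.1}$$

The second is the uniform Mordell–Lang theorem for tori ([ESS], [Rem]). A curve in $(\mathbb C^*)^2$ which contains no translate of a one-dimensional subtorus meets any subgroup of rank at most two in a number of points bounded in terms of its degree.

A *datum* consists of a change of basis $\gamma$, a positive integer $c_0$, and a variety $\mathcal W$ over $\overline{\mathbb Q}$ which gives a curve over $K$ as in case c). In setting (II) we discard finitely many values of $k$, so that the remaining fibres of $\mathcal W$ are curves whose components all have the properties stated in c).

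A point $p$ is *covered* by the datum if, for some $n\ge n_0$, we have $(\gamma p,\lambda,\lambda^n)\in\mathcal W$ and $h(\lambda)\le c_0/n$. The threshold $n_0$ is fixed by the next lemma.

**Lemma 13.** *For each datum there are $n_0$ and $N$ such that every orbit contains at most $N$ covered points.*

Proof. All the points of an orbit generate the same field $F$ over $\mathbb Q^{ab}$. For a covered point and large $n$, the equation of the curve gives a non-trivial equation of degree $O(n)$ for $\lambda$. Its coefficients have bounded degree over $\mathbb Q^{ab}$; in setting (II) this uses $k\in\mathbb Q^{ab}$. Moreover $\lambda$ determines $p$ up to boundedly many choices. So $[F:\mathbb Q^{ab}]=O(n)$.

Take two covered points of the orbit, with values $(\lambda,n)$ and $(\lambda',n')$, where $n\le n'$. Both $\lambda$ and $\lambda'$ have degree at most two over $F$. Hence $d=O(n)$, while $h(\lambda)+h(\lambda')\le2c_0/n$. If $n_0$ is large, (7.1) shows that $\lambda$ and $\lambda'$ are multiplicatively dependent.

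So all the values of $\lambda$ in the orbit lie in a group of rank at most one, and the pairs $(\lambda,\lambda^n)$ lie in a group of rank at most two. The uniform Mordell–Lang theorem bounds their number. QED

Proof of Theorem 2. First fix an algebraic $k\ne4$. Enumerate the algebraic points of $S_k$ and all the data. We claim that for some $R$ every $R$-deep point is among the first $R$ points or is covered by one of the first $R$ data.

Otherwise choose an exception $p_m$ for each $R=m$. A subsequence is generic in a variety of positive dimension. By Proposition 3, one datum covers infinitely many $p_m$, a contradiction. The claim and Lemma 13 bound the number of $R$-deep points in an orbit, and hence the number of classes of nodes.

Next let $k$ range over all the values $4\sin^2\pi\mu\ne4$ with $\mu\in\mathbb Q$. Enumerate the corresponding surfaces $S_k$, the irreducible curves in $\mathbb C^3$ over $\overline{\mathbb Q}$ on which $k$ is non-constant, and the data of setting (II). The same argument shows that, for some $R$, finitely many of these contain or cover all the $R$-deep points. Each curve meets each $S_k$ in boundedly many points. Each datum is controlled by Lemma 13. Each of the finitely many surfaces is controlled by the first part of the proof. So the number of classes of nodes is at most an absolute constant $N_*$.

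Finally let $k$ be transcendental, and suppose that $p\in S_k$ has $N_*+1$ inequivalent nodes. By Lemma 3, $p$ is integral over $\mathbb Z[k]$. Specialize $k$ to $4\sin^2\pi\mu'$ with $\mu'\in\mathbb Q$. The stabilizer can only grow, so nodes remain nodes. For all but finitely many such values the point remains admissible, and the $N_*+1$ triples remain distinct up to order and changes of two signs. This contradicts the previous case.

By Section 2, the first Betti number is bounded as stated. QED

**Remark 2.** The points of $S_k$ are the characters of pairs in $SL_2(\mathbb C)$ whose commutator has trace $k-2$, and $k\neq4$ means that the pair is irreducible. So the stabilizer in $\mathrm{Out}(F_2)$ of an irreducible character can be generated by a number of elements which depends only on the trace of the commutator. This number is absolutely bounded when the commutator has finite order or transcendental trace.
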